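\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\w}[1]{\mathsf{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Two coupled random matrices with arbitrary potentials:\\ joint limit, spectral curve and critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two Hermitian random matrices coupled through $\exp(n\Tr M_1M_2)$, with no smallness or convexity assumption. We show that the Schwinger--Dyson equation of the Harish-Chandra--Itzykson--Zuber integral has exactly one positive solution for any two compactly supported spectra, so that all mixed moments converge. We also give an exponential formula for the mixed resolvent of the limit, which locates its zeros. For the two-matrix model with arbitrary polynomial potentials it follows that the spectral curve is a maximal real curve, and that the limiting density can vanish only in the ways listed in a short table. In particular, the density is H\"older continuous with exponent $1/3$, its ramification index is at most six, and no $(p,q)$ critical point with $p,q\ge4$ occurs. We obtain corresponding lists for the external source model with any finite number of source eigenvalues and for the hard edge of the chiral two-matrix model.
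\end{abstract}

\tableofcontents

\section{Introduction}

The two-matrix model is the probability distribution
\begin{equation}\label{eq:model}
\frac1{Z_n}\exp\big(-n\Tr(V(M_1)+W(M_2)-M_1M_2)\big)\ud M_1\ud M_2
\end{equation}
on pairs of $n\times n$ Hermitian matrices, where $V$ and $W$ are real polynomials. It goes back to Itzykson and Zuber \cite{IZ}, and much of the interest in it comes from its critical points. One of these describes the Ising model on a random lattice \cite{BK}. More generally, Daul, Kazakov and Kostov \cite{DKK} constructed formal large $n$ solutions for all the $(p,q)$ minimal models of two-dimensional gravity, whereas a single matrix only reaches $p=2$. A chiral version of \eqref{eq:model}, with rectangular matrices, arose in quantum chromodynamics \cite{ADOS}. Its Gaussian case is the pair of coupled matrices studied by Akemann and Strahov \cite{AS}.

For one matrix, Deift, Kriecherbauer and McLaughlin \cite{DKM98} showed that the limiting density lives on finitely many intervals and vanishes only with integer or half-integer exponents. For coupled matrices, information of this kind has been obtained one model at a time, usually from a vector equilibrium problem. Silva and Zhang \cite{SZ} found such a problem for the product of two coupled Gaussian matrices. They built a four-sheeted Riemann surface from its solution, and read off the spectral curve and the behavior of the density at its endpoints. Similar descriptions exist for \eqref{eq:model} with $V$ even and $W$ an even quartic \cite{DK,DKMo}, and for its chiral analogue \cite{DGZ}. New exponents appear in these models, such as $1/3$, or $1/2$ at an interior point \cite{DG}. Mart\'inez-Finkelshtein and Silva \cite{MFS} classified the local behaviors in the external source model with two source eigenvalues, and found that $5/3$ is a further possibility.

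Less is known for general $V$ and $W$. Matytsin \cite{Mat} related the model to the complex Burgers equation. Guionnet and Zeitouni \cite{GZ} and Guionnet \cite{Gui} made the underlying variational problem rigorous and proved that the spectra of $M_1$ and $M_2$ converge. The loop equations show that the limit is algebraic \cite{Sta,Eyn}. By themselves they say little about its singularities, since they are also satisfied by the formal solutions of \cite{DKK}. For matrices with prescribed spectra, convergence of the \emph{joint} law is known at small coupling \cite{CGM}; at arbitrary coupling one has had to work with limit points \cite{BGH}.

This leaves three basic questions. Does the joint law converge? What does the spectral curve look like for general potentials? Which critical points are possible for genuinely Hermitian matrices? We answer the first two, and we reduce the third to an explicit short list. No vector equilibrium problem is needed. Its role is taken over by an exact formula, which turns the positivity of the limiting state into information on the sheets of the spectral curve.

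\section{Statement of results}

\subsection{Coupled pairs and the joint limit}

Let $a,b$ be bounded self-adjoint elements of a tracial $W^*$-probability space $(\mathcal M,\tau)$, with laws $\mu$ and $\nu$. For a monomial $F$ in $a$ and $b$ put
\[
\partial_aF=\sum_{F=F_1aF_2}F_1\otimes F_2,\qquad
\delta F=\sum_{F=F_1aF_2}\big(F_1a\otimes F_2-F_1\otimes aF_2\big),
\]
and extend linearly. We call $(a,b)$ a \emph{coupled pair} if
\begin{equation}\label{eq:SD}
(\tau\otimes\tau)(\delta F)=\tau\big(F[a,b]\big)\qquad\text{for all polynomials }F.
\end{equation}
This is the Schwinger--Dyson equation of the Harish-Chandra--Itzykson--Zuber integral. Any nonzero real coupling constant can be absorbed in $a$.

\begin{thm}\label{thm:unique}
Let $\mu$ and $\nu$ be compactly supported probability measures on $\R$.
\begin{enumerate}
\item[(a)] Up to joint law, there is exactly one coupled pair $(a,b)$ with marginals $\mu$ and $\nu$.
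\item[(b)] Let $A_n,B_n$ be $n\times n$ Hermitian matrices of bounded norm whose spectral measures tend to $\mu,\nu$. Let $U$ have density proportional to $\exp(n\Tr UA_nU^*B_n)$ with respect to Haar measure on the unitary group. Then $n^{-1}\Tr F(UA_nU^*,B_n)\to\tau(F(a,b))$ almost surely, for every polynomial $F$.
\end{enumerate}
\end{thm}

To describe the limit, define
\[
H(x,y)=1-\tau\big((x-a)^{-1}(y-b)^{-1}\big),\qquad x\notin\supp\mu,\quad y\notin\supp\nu.
\]
Let $s$ be a standard semicircular element, free from $\{a,b\}$, and consider the free Brownian bridge
\[
b_t=(1-t)a+tb+\sqrt{t(1-t)}\,s,\qquad 0\le t\le1.
\]
Write $\mu_t$ for its law and $G_t(z)=\tau((z-b_t)^{-1})$. For $0<t<1$ the measure $\mu_t$ has a continuous density $\rho_t$. The set $\cD=\{(t,\xi)\in(0,1)\times\R:\rho_t(\xi)>0\}$ is called the liquid region.

\begin{thm}\label{thm:formula}
Let $(a,b)$ be a coupled pair, and write $z_t=(1-t)x+ty$.
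\begin{enumerate}
\item[(a)] If $\im x\,\im y>0$, then
\[
H(x,y)=\exp\int_0^1G_t'(z_t)\ud t.
\]
\item[(b)] There is a function $f=u+i\pi\rho_t(\xi)$ on $(0,1)\times\R$, with $u$ real and bounded for $t$ in compact subsets of $(0,1)$, with the following property. Suppose that $\im x<0<\im y$, and let $\Phi(x,y)=(t_0,\xi)$ be determined by $z_{t_0}=\xi\in\R$. Then
\[
H(x,y)=\frac{y-x-f(t_0,\xi)}{y-x-\overline{f(t_0,\xi)}}\,\exp\int_0^1G_t'(z_t)\ud t.
\]
\item[(c)] In the sense of distributions on $(0,1)\times\R$,
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_\xi(\rho u)=0,\qquad
\partial_t(\rho u)+\partial_\xi\Big(\rho u^2-\frac{\pi^2}3\rho^3\Big)=0.
\end{equation}
\end{enumerate}
\end{thm}

The equations \eqref{eq:euler} are those of \cite{Mat,Gui}. The two product formulas appear to be new. They have the following consequences, on which the rest of the paper is built.
\begin{enumerate}
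\item[(Z1)] $H$ has no zeros with $\im x\,\im y>0$.
\item[(Z2)] $\Phi$ maps the zeros of $H$ with $\im x<0<\im y$ bijectively onto $\cD$.
\end{enumerate}

\subsection{The spectral curve}

Let $V$ and $W$ be real polynomials of degree at least two, not both quadratic. A pair $(a,b)$ as above is a \emph{Hermitian solution} of the loop equations if
\begin{equation}\label{eq:loop}
\tau\big((V'(a)-b)Q\big)=(\tau\otimes\tau)(\partial_aQ),\qquad
\tau\big((W'(b)-a)Q\big)=(\tau\otimes\tau)(\partial_bQ)
\end{equation}
for all polynomials $Q$. The link with \eqref{eq:model} is standard.

\begin{prop}\label{prop:limit}
Suppose in addition that $V$ and $W$ have even degree and positive leading coefficient. Then the normalized traces of the monomials in $M_1,M_2$ are tight under \eqref{eq:model}. Each of their joint limits in distribution is almost surely the law of a Hermitian solution.
\end{prop}

Our results hold for every Hermitian solution, whether or not it arises in this way. Let $G_\mu,G_\nu$ be the Cauchy transforms $\tau((x-a)^{-1})$ and $\tau((y-b)^{-1})$, and set
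\begin{equation}\label{eq:E}
\begin{gathered}
Y(x)=V'(x)-G_\mu(x),\qquad X(y)=W'(y)-G_\nu(y),\\
E(x,y)=(Y(x)-y)(X(y)-x)H(x,y).
\end{gathered}
\end{equation}
That $E$ is a polynomial is known from the physics literature \cite{Eyn,EO}. The \emph{spectral curve} $\Sigma$ is the compact Riemann surface of $E(x,y)=0$, and $\Sigma(\R)$ is the fixed set of complex conjugation on it. Let $\cX^\pm\subset\Sigma$ be the graph of $Y$ over $\pm\im x>0$, and let $\cY^\pm$ be the graph of $X$ over $\pm\im y>0$. Let $\cL$ consist of the points with $\im x<0<\im y$ near which $H$ vanishes identically on $\Sigma$.

\begin{thm}\label{thm:curve}
For every Hermitian solution, $E$ is an irreducible polynomial with real coefficients. The set $\Sigma\setminus\Sigma(\R)$ has two components. Up to finitely many arcs and points, one of them, $\Sigma^+$, is the disjoint union of $\cX^+$, $\cL$ and $\cY^-$. The surface $\Sigma^+$ is planar. Hence, if $\Sigma$ has genus $g$, then $\Sigma(\R)$ consists of $g+1$ circles, the largest number allowed by Harnack's inequality.
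\end{thm}

The analogous property of dimer models is due to Kenyon, Okounkov and Sheffield \cite{KOS}. The description of a liquid region by an algebraic curve follows the pattern found by Kenyon and Okounkov \cite{KO}.

\subsection{Critical points}

\begin{thm}\label{thm:class}
For every Hermitian solution, $\mu$ has a continuous density $\rho$, supported on finitely many intervals and real analytic where it is positive. It has finitely many zeros in $\supp\mu$. Let $x_0$ be one of them, and let $q$ be the order of $x-x_0$ at the boundary point of $\cX^+$ above $x_0$. On each side of $x_0$ which meets the support, $\rho$ is a convergent power series in $|x-x_0|^{1/q}$, with leading term $c\,|x-x_0|^{\kappa}$, $c>0$. Then $q\le6$, and the exponents are among those of Table~\ref{tab}. In particular, $\rho$ is H\"older continuous with exponent $1/3$.
\end{thm}

\begin{table}[h]
\centering
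\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|l|l}
$q$ & exponent at an endpoint & the two exponents at an interior point\\ \hline
1 & & $\{2j,2j\}$\\
2 & $j-\frac12$ & $\{\frac12,\frac j2\}$;\quad $\{\frac32,\frac j2\}$, $j\ge3$\\
3 & $\frac{2j}3$, $3\nmid j$ & $\{\frac13,\frac13\}$;\quad $\{\frac53,\frac53\}$\\
4 & $\frac12$;\quad $\frac32$ & $\{\frac12,\frac j4\}$, $j\ge3$ odd;\quad $\{\frac32,\frac j4\}$, $j\ge7$ odd\\
5 & & $\{\frac25,\frac25\}$\\
6 & & $\{\frac13,\frac13\}$
\end{tabular}
\caption{The admissible zeros of the limiting density. Here $j$ is a positive integer.}\label{tab}
\end{table}

For coprime $2\le p<q$, a \emph{$(p,q)$ critical point} is a branch of $E=0$ at a finite point with Puiseux characteristic $(p;q)$, that is, of the type of the cusp $z\mapsto(z^p,z^q)$.

\begin{cor}\label{cor:pq}
Every singular branch of the spectral curve of a Hermitian solution at a finite point has Puiseux characteristic
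\[
(2;2j+1),\qquad (3;5),\qquad (3;2j)\ \text{with }j\ge2,\ 3\nmid j,\qquad\text{or}\qquad(4;6,2j+1)\ \text{with }j\ge3.
\]
In particular, there is no $(p,q)$ critical point with $p\ge4$, and no $(3,q)$ critical point with $q\ge7$ odd.
\end{cor}

The Ising point $(3,4)$ is on this list. The tricritical Ising point $(4,5)$ and all higher unitary points $(m,m+1)$ are not. The corresponding formal solutions of \cite{DKK} are therefore never the joint law of two bounded self-adjoint operators.

Theorem~\ref{thm:class} gives necessary conditions. We do not prove that every entry of the table occurs, and we do not treat local eigenvalue statistics. Section~\ref{sec:example} shows that the rows $q=5$ and $q=6$ do occur in \eqref{eq:model}, so the bounds $6$ and $1/3$ are sharp. The examples come from Gaussian perturbations of singular one-matrix models, a mechanism studied in \cite{CKLW}.

\subsection{The external source model and the chiral model}

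In the next statement, a limiting density means that of any limit point of the empirical measure.

\begin{thm}\label{thm:other}
\begin{enumerate}
\item[(a)] Let $M$ have density proportional to $\exp(-n\Tr(V(M)-B_nM))$, where $V$ is a polynomial of even degree with positive leading coefficient. Assume that the Hermitian matrices $B_n$ have bounded norm and a finitely supported limiting spectral measure. Then the limiting density of $M$ is continuous and supported on finitely many intervals. Its exponents are half-integers at endpoints, and $\{2j,2j\}$, $\{\frac13,\frac13\}$ or $\{\frac53,\frac53\}$ at interior zeros.
\item[(b)] Fix $k\ge0$. Let $X_1$ and $X_2$ be complex matrices of sizes $n\times(n+k)$ and $(n+k)\times n$, with joint density proportional to
\[
\exp\big(-n\Tr\big(V(X_1X_1^*)+W(X_2^*X_2)-X_1X_2-(X_1X_2)^*\big)\big),
\]
where $V,W$ are nonconstant polynomials with positive leading coefficients, not both linear. Then the limiting density of the squared singular values of $X_1$ either vanishes near $0$, or is asymptotic to $cx^\gamma$ with
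\[
\gamma\in\{-\tfrac13,-\tfrac14,\tfrac14,\tfrac13\}\cup\{-\tfrac12,\tfrac12,\tfrac32,\dots\}.
\]
Moreover, the limiting singular value distribution of $X_1X_2$ is determined by those of the two factors.
\end{enumerate}
\end{thm}

Part (a) extends the list of \cite{MFS} from two source eigenvalues to any finite number.

\subsection{About the proofs and plan of the paper}

The main observation is that \eqref{eq:SD} is inherited by the pair $(a,b_t)$. This gives a linear transport equation for its mixed resolvent, whose characteristics are the complex segments $z_t$. A segment can create a zero of $H$ only when it crosses the real axis, and Biane's subordination \cite{Bia} determines what happens there. This proves Theorem~\ref{thm:formula} in Section~\ref{sec:bridge}. In Section~\ref{sec:unique} we deduce Theorem~\ref{thm:unique} from a convexity property of \eqref{eq:euler}, in the spirit of the monotonicity argument of Lasry and Lions \cite{LL}. Section~\ref{sec:curve} cuts the spectral curve into pieces with the help of (Z1) and (Z2), and Section~\ref{sec:local} counts the angles of these pieces at a point. Section~\ref{sec:models} returns to the matrix models.

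\paragraph{Notation.} We write $\tr=n^{-1}\Tr$ and $v=t(1-t)$. Superscripts $\pm$ on functions denote boundary values from the upper and lower half-planes.

\section{Analysis of the free bridge}\label{sec:bridge}

In this section $(a,b)$ is a coupled pair and $0<t<1$.

\subsection{A transport equation}

The trace of a monomial in $a,b,s$ is a sum over the non-crossing pairings of its letters $s$. Each pairing contributes the product, over the regions that it cuts out, of the traces of the words in $a,b$ read along those regions \cite{NS}. In particular,
\begin{equation}\label{eq:stein}
\tau(sQ)=(\tau\otimes\tau)(\partial_sQ).
\end{equation}

\begin{lem}\label{lem:inherit}
Let $F$ be a polynomial in $a$ and $b_t$, and let $\delta_t$ be defined like $\delta$, with $b_t$ in place of $b$. Then $(\tau\otimes\tau)(\delta_tF)=t^{-1}\tau(F[a,b_t])$.
\end{lem}

\begin{proof}
First, \eqref{eq:SD} holds for monomials in $a,b,s$, with $\delta s=0$. Indeed, a pairing contributes to the left-hand side only if no pair straddles the letter $a$ at which the monomial is split, so that this letter lies in the outer region. On the right-hand side $[a,b]$ also lies in the outer region. It remains to apply \eqref{eq:SD} to the word of that region, for each pairing.

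Now let $F$ be a monomial in $a,b_t$. Since $\delta b_t=(1-t)\delta a$,
\[
\tau(F[a,b])=(\tau\otimes\tau)(\delta_tF)+(1-t)\sum_{F=F_1b_tF_2}\big(\tau(F_1a)\tau(F_2)-\tau(F_1)\tau(aF_2)\big).
\]
By \eqref{eq:stein} with $Q=aF-Fa$, the sum equals $-v^{-1/2}\tau(F[a,s])$. The lemma follows, because $[a,b_t]=t[a,b+(1-t)v^{-1/2}s]$.
\end{proof}

For $x\notin\supp\mu$ and $z\notin\supp\mu_t$ put
\[
A=(x-a)^{-1},\quad R=(z-b_t)^{-1},\quad G=\tau(R),\quad K=\tau(AR),\quad H_t(x,z)=1-tK.
\]
A tilde means that $z$ is replaced by $\tilde z$. Lemma~\ref{lem:inherit} applies to $F=RA\tilde R$, by expansion at infinity and analytic continuation. We have
\[
\delta_tF=RA\otimes\tilde R-R\otimes A\tilde R,\qquad b_tF-Fb_t=(z-\tilde z)F+RA-A\tilde R,
\]
and $\tau(F[a,b_t])=\tau(a(b_tF-Fb_t))$. Since $aA=xA-1$, we obtain
\begin{equation}\label{eq:key}
t(K\tilde G-G\tilde K)=(z-\tilde z)\,\tau(aRA\tilde R)+x(K-\tilde K)-(G-\tilde G).
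\end{equation}

\begin{lem}\label{lem:transport}
We have $\partial_tH_t+\dfrac{z-x}t\,\partial_zH_t=G_t'(z)H_t$.
\end{lem}

\begin{proof}
Divide \eqref{eq:key} by $z-\tilde z$ and let $\tilde z\to z$. With primes denoting $z$-derivatives,
\[
\tau(aRAR)=t(GK'-KG')-xK'+G'.
\]
Next, $\partial_tb_t=(b_t-a)/t-s/(2\sqrt v)$ and $\partial_tK=\tau(RAR\,\partial_tb_t)$. Here $\tau(RARb_t)=-zK'-K$, and \eqref{eq:stein} gives $\tau(sRAR)=-2\sqrt v\,GK'$. Therefore
\[
t\,\partial_tK=-zK'-K-\tau(aRAR)+tGK'=-(z-x)K'-K-(1-tK)G',
\]
which is the claim.
\end{proof}

\subsection{Boundary values}

Put $c=(1-t)a+tb$, $\omega=z-vG$ and $r=(\omega-c)^{-1}$. The following lemma is essentially contained in \cite{Bia}.

\begin{lem}\label{lem:sub}
Let $B,C\in W^*(a,b)$ and $z,\tilde z\notin\R$. Then $v\tau(rr^*)\le1$ and
\begin{equation}\label{eq:sub}
\tau(BR)=\tau(Br),\qquad
\tau(BRC\tilde R)=\tau(BrC\tilde r)+v\,\tau(RC\tilde R)\,\tau(\tilde rBr).
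\end{equation}
Moreover, $|\tau(BR)|\le v^{-1/2}\|B\|$ and $|\partial_z\tau(BR)|\le \mathrm{const}\cdot v^{-1}\|B\|(1+|\im z|^{-2/3})$.
\end{lem}

\begin{proof}
Substitute $R=r+r(\sqrt v\,s-vG)R$ and apply \eqref{eq:stein}. The terms containing $G$ cancel, and \eqref{eq:sub} follows.

Let $\eta=\im z>0$ and $g=|\im G|$. Then $\im\omega=\eta+vg$, and $G=\tau(r)$ gives $g=\im\omega\,\tau(rr^*)$. Hence $1-v\tau(rr^*)=\eta/(\eta+vg)>0$, which gives the first bound. Furthermore,
\[
\re\big(1-v\tau(r^2)\big)=1-v\tau(rr^*)+2v\tau\big((\im r)^2\big)\ge\frac{\eta}{\eta+vg}+2vg^2\ge\mathrm{const}\cdot\min(1,\eta^{2/3}).
\]
The second bound follows from $\partial_z\tau(Br)=-\tau(Br^2)/(1-v\tau(r^2))$.
\end{proof}

Thus $G$ and $K$ extend from each half-plane to real $z=\xi$, continuously in $(t,x,z)$. In particular $\pi\rho_t=-\im G^+$ is continuous. On $\cD$ we have $\im\omega^+=\pi v\rho_t>0$, so $r=r^+$ is a bounded operator. Define
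\[
\alpha=v\,\tau(r^*ar)\in[-\|a\|,\|a\|],\qquad f=\frac{\xi-\alpha}t-G^+\quad\text{on }\cD,\qquad f=0\quad\text{off }\cD.
\]
Then $\im f=\pi\rho_t$, and $f$ is bounded for $t$ in compact subsets of $(0,1)$.

\begin{lem}\label{lem:jump}
Let $w=(\xi-x)/t$. On $\cD$ we have $(w-\bar f)H_t^+(x,\xi)=(w-f)H_t^-(x,\xi)$. Off $\cD$ we have $H_t^+=H_t^-$.
\end{lem}

\begin{proof}
Take $\tilde z=\bar z$ and let $z\to\xi$ from above. Off $\cD$ we have $\im\omega\to0$, so
\[
|K-\tilde K|=2\im\omega\,|\tau(Arr^*)|\le2v^{-1}\|A\|\im\omega\to0 .
\]
On $\cD$, use \eqref{eq:sub} and the identity $(z-\tilde z)\tau(RA\tilde R)=\tilde K-K$. They show that $(z-\tilde z)\tau(aRA\tilde R)$ tends to $-\alpha(K^+-K^-)$. Hence \eqref{eq:key} becomes
\[
t(K^+G^--G^+K^-)=(x-\alpha)(K^+-K^-)-(G^+-G^-).
\]
This is equivalent to $(x-\alpha-tG^-)H_t^+=(x-\alpha-tG^+)H_t^-$. Finally, $x-\alpha-tG^+=t(f-w)$ and $x-\alpha-tG^-=t(\bar f-w)$.
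\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}

Let $x,y\notin\R$. Since $(z_t-x)/t=y-x$, Lemma~\ref{lem:transport} gives
\[
\frac{\mathrm d}{\mathrm dt}H_t(x,z_t)=G_t'(z_t)H_t(x,z_t)\qquad\text{whenever }z_t\notin\R.
\]
The function $H_t(x,z_t)$ tends to $1$ as $t\to0$ and to $H(x,y)$ as $t\to1$. This proves (a). In case (b), $G_t'(z_t)$ is integrable across $t_0$ by Lemma~\ref{lem:sub}. We integrate on both sides of $t_0$ and apply Lemma~\ref{lem:jump} with $w=y-x$. Note that $w\ne\bar f$, since $\im w>0$.

For (c), put $\Lambda(t,z,w)=\log H_t(z-tw,z)$. By Lemma~\ref{lem:sub}, for large $|w|$ it has an expansion $\sum_{k\ge1}\Lambda_k(t,z)w^{-k}$, locally uniformly in $t$ and in $z$ up to the real axis. Lemma~\ref{lem:transport} reads $\partial_t\Lambda+w\partial_z\Lambda=G_t'$, so $\partial_t\Lambda_k+\partial_z\Lambda_{k+1}=0$ for $k\ge1$. The boundary values satisfy the same equations as distributions. By Lemma~\ref{lem:jump}, $\Lambda_k^+-\Lambda_k^-=-(f^k-\bar f^k)/k$. Hence
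\[
\partial_t\im\frac{f^k}k+\partial_\xi\im\frac{f^{k+1}}{k+1}=0,
\]
and the cases $k=1,2$ are \eqref{eq:euler}. \qed

\medskip
Property (Z1) is immediate from (a). By (b), the zeros with $\im x<0<\im y$ are exactly the points $(\xi-tf,\,\xi+(1-t)f)$ with $(t,\xi)\in\cD$. This is (Z2).

\section{Uniqueness and convergence}\label{sec:unique}

\subsection{Convexity along two bridges}

\begin{lem}\label{lem:convex}
Let $\lambda_t(m)$ and $\hat\lambda_t(m)$, $0<m<1$, be the quantile functions of the bridges of two coupled pairs. Then $t\mapsto\int_0^1(\lambda_t-\hat\lambda_t)^2\ud m$ is convex on $[0,1]$.
\end{lem}

\begin{proof}
We first pass to Lagrangian coordinates, as in \cite{Wag}. By \eqref{eq:euler}, the function $N(t,\xi)=\mu_t((-\infty,\xi])$ is locally Lipschitz, with $\partial_\xi N=\rho$ and $\partial_tN=-\rho u$. Let $\chi(t,m)$ be $C^1$ on $[0,1]^2$ and vanish for $t$ near $0$ and $1$. Since $\rho$ and $u$ are locally bounded, Lipschitz test functions are allowed in \eqref{eq:euler}. Test the first equation with $\xi\chi(t,N)$ and the second with $\chi(t,N)$. Regarding $u$ and $\rho$ as functions of $(t,m)$ through $\xi=\lambda_t(m)$, we find
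\begin{equation}\label{eq:lagr}
\partial_t\lambda=u,\qquad \iint\Big(u\,\partial_t\chi-\frac{\pi^2}3\rho^3\,\partial_m\chi\Big)\ud m\ud t=0.
\end{equation}
By approximation, \eqref{eq:lagr} holds for Lipschitz $\chi$.

Fix $t$. The density $\rho_t$ is continuous and vanishes at the ends of every gap. So $\rho$ is a continuous function of $m$, zero at $m=0,1$ and positive almost everywhere. For continuous $\varphi\ge0$, the change of variables $m=N(t,\xi)$ gives
\[
\int\varphi\ud\lambda_t\ge\int\frac{\varphi}{\rho}\ud m,\qquad\text{with equality for }\varphi=\rho^3 .
\]
Put $d=\lambda-\hat\lambda$ and $P=\frac{\pi^2}3(\rho^3-\hat\rho^3)$. It follows that the Stieltjes integral of $P$ against $d$ satisfies
\begin{equation}\label{eq:mono}
\int P\ud d\le\int P\Big(\frac1\rho-\frac1{\hat\rho}\Big)\ud m\le0.
\end{equation}

Extend $d$ by constants outside $0<m<1$, and let $d_\varepsilon$ be its mollification in $m$. Take $\chi=\theta(t)d_\varepsilon$, with $0\le\theta\in C_c^\infty(0,1)$, in the difference of the two equations \eqref{eq:lagr}. As $P$ is continuous in $m$ and vanishes at $m=0,1$, the limit $\varepsilon\to0$ gives
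\[
\iint\theta\,(\partial_td)^2\ud m\ud t-\frac12\iint\theta''d^2\ud m\ud t=\int\theta\Big(\int P\ud d\Big)\ud t.
\]
By \eqref{eq:mono}, $\iint\theta''d^2\ge0$. So $\int d^2\ud m$ is convex on $(0,1)$. It is continuous on $[0,1]$, because the bridges are continuous in norm.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}

Take two coupled pairs with the same marginals. The convex function of Lemma~\ref{lem:convex} is nonnegative and vanishes at $t=0,1$, so the two bridges have the same laws $\mu_t$. By Theorem~\ref{thm:formula}(a) the pairs have the same $H$, and hence the same moments $\tau(a^ib^j)$.

Equation \eqref{eq:SD} expresses $\tau(Fab)-\tau(Fba)$ through products of moments of lower degree. By traciality, this allows us to exchange any two adjacent letters of a monomial. By induction on the degree, all moments are determined by the $\tau(a^ib^j)$. This proves uniqueness.

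Now take $a=UA_nU^*$ and $b=B_n$ as in (b), and set $D_F=\tr(F[a,b])-(\tr\otimes\tr)(\delta F)$. Let $\partial_{ij}$ be the invariant vector field on the unitary group with $\partial_{ij}a=[E_{ij},a]$, where $E_{ij}$ is a matrix unit. Integration by parts gives, for smooth $\varphi$,
\[
\E[D_F\varphi]=-n^{-2}\,\E\sum_{i,j}F_{ij}\,\partial_{ij}\varphi .
\]
For $\varphi=\overline{D_F}$ the sum is a polynomial in normalized traces, hence bounded. Thus $\E|D_F|^2=O(n^{-2})$, and $D_F\to0$ almost surely. So almost surely every limit point of the joint moments is the law of a coupled pair with marginals $\mu,\nu$. Limit points exist because the norms are bounded. This gives existence in (a), and (b) follows from uniqueness. \qed

\section{The spectral curve}\label{sec:curve}

In this section and the next, $(a,b)$ is a Hermitian solution. Taking $Q=aF-Fa$ in the first equation of \eqref{eq:loop} gives \eqref{eq:SD}. So $(a,b)$ is a coupled pair, and (Z1) and (Z2) hold.

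\subsection{The algebraic equation}

\begin{lem}\label{lem:irr}
$E$ is an irreducible real polynomial. Its degrees in $x$ and $y$ are $\deg V$ and $\deg W$, and the leading coefficient in each variable is constant.
\end{lem}

\begin{proof}
The choice $Q=(x-a)^{-1}(y-b)^{-1}$ in the first equation of \eqref{eq:loop} gives
\begin{equation}\label{eq:half}
(Y(x)-y)H(x,y)=V'(x)-y-\tau\Big(\frac{V'(x)-V'(a)}{x-a}\,(y-b)^{-1}\Big).
\end{equation}
This is a polynomial in $x$ with the same leading term as $V'$. By symmetry, $(X(y)-x)H$ is a polynomial in $y$. So the Laurent expansion of $E$ at infinity has no negative powers, and the statements on the degrees follow.

For large $x$, the polynomial $E(x,\cdot)$ has the root $Y(x)$, and the $\deg W-1$ large solutions of $X(y)=x$. Since $V$ and $W$ are not both quadratic, these roots are distinct. They are therefore simple and exhaust all roots. The large solutions of $X(y)=x$ are permuted cyclically around $x=\infty$, so they belong to one irreducible factor. Any other factor would be linear in $y$ with constant leading coefficient, and would force $Y$ to be a polynomial. This is impossible, as $G_\mu(x)\sim1/x$.
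\end{proof}

In particular, $Y$ is algebraic and locally bounded. Hence it extends continuously from the upper half-plane to $\R$, and $\mu$ has the continuous semialgebraic density
\begin{equation}\label{eq:density}
\rho(x)=\frac1\pi\im Y^+(x).
\end{equation}
Its support is a finite union of intervals.

\subsection{Faces and edges}

The set $\Gamma\subset\Sigma$ on which $x$ or $y$ is real or infinite is a finite graph. On each of its faces the three factors of $E$ in \eqref{eq:E} are holomorphic, so one of them vanishes identically. Only one does, since $\partial_yE$ does not vanish identically on $\Sigma$. Thus each face lies in exactly one of the disjoint open sets
\[
\cX^+,\quad\cX^-,\quad\cY^+,\quad\cY^-,\quad\cL,\quad\overline{\cL},
\]
where $\overline\cL$ is the complex conjugate of $\cL$. Here we used (Z1). In particular, a face with $\im x\,\im y>0$ lies in one of the first four sets.

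\begin{lem}\label{lem:edges}
Let $e$ be an edge of $\Gamma$ which is not contained in one of $\cX^\pm,\cY^\pm$. Up to complex conjugation, one of the following holds.
\begin{enumerate}
\item[(i)] $x$ and $y$ are both real on $e$, and $e\subset\Sigma(\R)$.
\item[(ii)] $x$ is real and $\im y>0$ on $e$, and $e$ separates $\cX^+$ from $\cL$.
\item[(iii)] $y$ is real and $\im x<0$ on $e$, and $e$ separates $\cY^-$ from $\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
All but finitely many points of $\Sigma$ are determined by $(x,y)$, so an edge on which both are real is fixed by conjugation.

Suppose that $x$ is real and $\im y>0$ on $e$. The function $X(y)-x$ is holomorphic across $e$. So neither side of $e$ lies in $\cY^+$, since otherwise $e\subset\cY^+$. By (Z1), the side with $\im x>0$ lies in $\cX^+$. The other side does not lie in $\cX^-$, because $Y^-=\overline{Y^+}$ has negative imaginary part there. Hence it lies in $\cL$. The case in which $y$ is real and $\im x<0$ is symmetric.
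\end{proof}

\subsection{Proof of Theorem~\ref{thm:curve}}

Let $S$ be the union of $\cX^+$, $\cL$, $\cY^-$ and the open edges of types (ii) and (iii). By Lemma~\ref{lem:edges}, $S$ and its conjugate are disjoint open sets which cover $\Sigma\setminus\Sigma(\R)$, except for finitely many points. A small punctured neighborhood of each exceptional point is connected, so it lies in one of the two sets. Therefore $\Sigma(\R)$ separates $\Sigma$. The complement of the real locus of a connected real curve has at most two components, so it has exactly two. One of them, $\Sigma^+$, differs from $S$ by a finite set.

Define $\Psi:S\to\R^2$ by
\[
\Psi=
\begin{cases}
(-\im x,\ \re x)&\text{on $\cX^+$ and the edges of type (ii)},\\
\Phi(x,y)&\text{on }\cL,\\
(1-\im y,\ \re y)&\text{on $\cY^-$ and the edges of type (iii)}.
\end{cases}
\]
The first coordinate of $\Phi$ is $\im x/(\im x-\im y)$, so $\Psi$ is continuous. The three pieces are mapped into $\{t\le0\}$, $\{0<t<1\}$ and $\{t\ge1\}$. The map is injective on the first and the third piece. By (Z2), it is injective on $\cL$ after finitely many points are removed. By invariance of domain, $\Sigma^+$ minus a finite set is homeomorphic to a plane domain. So $\Sigma$ is the double of a bordered surface of genus zero, which must have $g+1$ boundary circles. \qed

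\section{Local analysis of the spectral curve}\label{sec:local}

\subsection{Sectors}

Fix $x_0\in\R$. Let $P\in\Sigma$ be the limit of the points of $\cX^+$ as $x\to x_0$, and let $y_0=y(P)$. Let $q$ and $p$ be the orders of $x-x_0$ and $y-y_0$ at $P$. \emph{Angles are measured in units of $\pi$.}

The arcs on which $x$ is real cut a small disc around $P$ into $2q$ \emph{$x$-sectors} of opening $1/q$, on which $\im x$ has alternating signs. We define $y$-sectors in the same way. Since $x$ is injective on $\cX^+$, this set occupies exactly one $x$-sector. Likewise, $\cY^-$ occupies one $y$-sector or stays away from $P$.

Suppose that $\rho(x_0)>0$, that is, $\im y_0>0$. No sector at $P$ lies in $\cY^+$, since otherwise the whole disc would. By (Z1), all $x$-sectors with $\im x>0$ lie in $\cX^+$. So $q=1$, and $\rho$ is real analytic at $x_0$.

From now on $y_0$ is real. Choose a local coordinate $z$ with
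\[
x-x_0=\pm z^q,\qquad y-y_0=\sum_{j\ge p}c_jz^j,\qquad c_p\neq0.
\]
If $P\in\Sigma(\R)$, we arrange that conjugation is $z\mapsto\bar z$ and that $\Sigma^+$ is the half-disc $\im z>0$. The $c_j$ are then real. If $P\notin\Sigma(\R)$, the whole disc lies in $\Sigma^+$.

Going around $P$ inside $\Sigma^+$, we meet one sector $\w X$ of $\cX^+$, at most one sector $\w Y$ of $\cY^-$, and sectors $\w L$ of $\cL$. By Lemma~\ref{lem:edges}, the sectors $\w L$ alternate with the others. Up to reversal, the possible patterns are
\begin{align*}
&\w{XL},\ \w{XLYL}\quad\text{(read cyclically)}&&\text{if }P\notin\Sigma(\R),\\
&\w X,\ \w{XL},\ \w{LXL},\ \w{XLY},\ \w{LXLY},\ \w{XLYL},\ \w{LXLYL}&&\text{if }P\in\Sigma(\R).
\end{align*}
We use the following rules.
\begin{enumerate}
\item[(S1)] $\w X$ has opening $1/q$, and $\w Y$ has opening $1/p$.
\item[(S2)] Each $\w L$ lies in an $x$-sector with $\im x<0$ and in a $y$-sector with $\im y>0$. Its opening is at most $1/\max(p,q)$, and may be zero.
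\item[(S3)] An $\w L$ which is not adjacent to $\w Y$ is a full $x$-sector, and then $p\le q$. An $\w L$ which is not adjacent to $\w X$ is a full $y$-sector, and then $q\le p$.
\item[(S4)] The two rays bounding $\w X$ lie over the two sides of $x_0$. If such a ray is real, then $\rho=0$ on that side. If it borders on an $\w L$, then $\pi\rho=\im y>0$ along it. The exponent on that side is then $j/q$, where $j$ is the first index with $\im(c_jz^j)\ne0$ on the ray.
\end{enumerate}

The next lemma is where (Z2) enters.

\begin{lem}\label{lem:inj}
Suppose that $p=q=m$ and that some $\w L$ has opening $1/m$. Let $r>m$ be the next index with $c_r\ne0$. There are $2r$ directions at $P$, spaced by $1/r$ and marked alternately $+$ and $-$, such that at most one of each sign lies strictly inside the sectors $\w L$. If $P\in\Sigma(\R)$, these directions are the multiples of $1/r$.
\end{lem}

\begin{proof}
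By (S2), $(y-y_0)/(x-x_0)$ tends to a negative number at $P$. So there is $t_0\in(0,1)$ for which
\[
\zeta=(1-t_0)(x-x_0)+t_0(y-y_0)=t_0c_rz^r+\cdots .
\]
The set $\im\zeta=0$ consists of $2r$ arcs from $P$, on which $\zeta$ is alternately positive and negative. We take their tangents as the directions. An arc whose tangent is strictly inside an $\w L$ starts in $\cL$. The map $\Phi$ sends it onto a one-sided neighborhood of $(1-t_0)x_0+t_0y_0$ in the line $t=t_0$, on the side given by the sign of $\zeta$. Two such arcs of the same sign would contradict (Z2).
\end{proof}

\subsection{Points outside the real locus}

Here the openings add up to $2$, and $\rho>0$ on both sides of $x_0$. The pattern $\w{XL}$ forces $q=1$. For $\w{XLYL}$ we need
\[
2-\frac1p-\frac1q\le\frac2{\max(p,q)},
\]
which leaves the following cases.

\emph{$q=1$.} The density is analytic and nonnegative at $x_0$, so its zero has even order.

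\emph{$(q,p)=(2,1)$.} The rays bounding $\w X$ are perpendicular, so $\im(c_1z)$ is nonzero on at least one of them. The exponents are $\{\frac12,\frac j2\}$.

\emph{$(q,p)=(3,1)$.} Both sectors $\w L$ have opening $1/3$. So $\w X$ is the middle third of the half-plane $\im(c_1z)>0$, and the exponents are $\{\frac13,\frac13\}$.

\emph{$(q,p)=(2,2)$.} The sectors $\w L$ have opening $1/2$ and are opposite to each other. Each contains a direction of Lemma~\ref{lem:inj}, and the signs of opposite directions differ by $(-1)^r$. So $r$ is odd. If $r\ge5$, each sector contains two directions. Hence $r=3$. On the rays bounding $\w X$ the term $c_2z^2$ is real, and $\im(c_3z^3)$ is nonzero on at least one of them. The exponents are $\{\frac32,\frac j2\}$ with $j\ge3$.

\subsection{Points on the real locus}

Here the openings add up to $1$. We list the sectors starting from the direction $0$.

\emph{Pattern $\w X$.} Then $q=1$ and $x_0\notin\supp\mu$.

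\emph{Pattern $\w{XL}$.} Then $q=2$. The point $x_0$ is an endpoint, and the exponent is $j/2$ for the first odd $j$ with $c_j\ne0$. The same conclusion holds whenever $q=2$ and the pattern starts with $\w X$.

\emph{Pattern $\w{LXL}$.} Then $q=3$ and $p\le3$. Since $\im y>0$ in the first and the last $y$-sector, $p$ is odd. For $p=1$ the exponents are $\{\frac13,\frac13\}$. For $p=3$, the sectors $\w L$ are $(0,\frac13)$ and $(\frac23,1)$. They contain the directions $\frac1r$ and $\frac{r-1}r$ of Lemma~\ref{lem:inj}, so $r$ is odd. If $r\ge7$, the first one also contains $\frac2r$. Hence $r=5$, and the exponents are $\{\frac53,\frac53\}$.

\emph{Pattern $\w{XLY}$.} The point $x_0$ is an endpoint, and $0\le1-\frac1p-\frac1q\le1/\max(p,q)$. So either $q=2$ and $p\le4$, or $(q,p)$ is $(3,2)$, $(4,2)$ or $(3,3)$. The pairs $(3,2)$ and $(4,2)$ give the exponents $\frac23$ and $\frac12$.

For $(3,3)$, let $j$ be the first index not divisible by $3$ with $c_j\ne0$. The ray $\frac13$ bounds $\w X$, so $\im y>0$ on it. The function $x$ is real on the ray $\frac23$, while $\im x<0$ on $\w L$ and on its common edge with $\w Y$. So this ray lies inside $\w Y$, where $\im y<0$. Therefore
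\[
c_j\sin\frac{j\pi}3>0>c_j\sin\frac{2j\pi}3 ,
\]
which forces $j$ to be even. The exponent is $j/3$.

\emph{Pattern $\w{LXLY}$.} By (S3) we have $p\le q$, and $0\le1-\frac2q-\frac1p\le\frac1q$. As $\im y$ is positive in the first $y$-sector and negative in the last, $p$ is even. So $(q,p)$ is one of
\[
(4,2),\qquad(5,2),\qquad(6,2),\qquad(4,4).
\]
The sector $\w X$ is bounded by the rays $\frac1q$ and $\frac2q$. By (S4), the first three pairs give $\{\frac12,\frac j4\}$ with $j\ge3$ odd, $\{\frac25,\frac25\}$ and $\{\frac13,\frac13\}$.

For $(4,4)$, the sectors $\w L$ are $(0,\frac14)$ and $(\frac12,\frac34)$. Each contains a direction of Lemma~\ref{lem:inj}, hence exactly one. From the first sector, $r\le8$. For $r=5$ the directions $\frac15,\frac35$ have the same sign, and so do $\frac18,\frac58$ for $r=8$. For $r=7$ the second sector contains $\frac47$ and $\frac57$. Hence $r=6$, and the exponents are $\{\frac32,\frac j4\}$ with $j\ge7$ odd.

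\emph{Pattern $\w{XLYL}$.} This is the previous pattern with $x$ and $y$ exchanged, and $x_0$ is an endpoint. So either $q=2=\min(p,q)$, or $p=q=4$ and $r=6$. In the second case the exponent is $\frac32$.

\emph{Pattern $\w{LXLYL}$.} By (S3), $p=q$, and $0\le1-\frac4q\le\frac1q$. Since $\im x<0$ in the first and the last $x$-sector, $q$ is odd. So $q=5$, and all three sectors $\w L$ have opening $\frac15$. Each contains a direction of Lemma~\ref{lem:inj}, which is impossible.

\subsection{Proofs of Theorem~\ref{thm:class} and Corollary~\ref{cor:pq}}

The cases above give Table~\ref{tab}. The zeros of $\rho$ in the support are finite in number, because $\rho$ is semialgebraic. The convergent expansions come from \eqref{eq:density}. All exponents are at least $1/3$, which gives the H\"older continuity. This proves Theorem~\ref{thm:class}.

For the corollary, let $P$ be a finite point of $\Sigma$ at which both $x$ and $y$ are ramified. By conjugation, assume that $P$ is in the closure of $\Sigma^+$. It is not in $\cX^+$ or $\cY^-$, where one of $x,y$ is a coordinate. It is not in $\cL$. Otherwise $(1-t)x+ty$ would be ramified at $P$ for the value of $t$ given by $\Phi(P)$, and this contradicts (Z2) as in Lemma~\ref{lem:inj}. If $P$ is on the boundary of neither $\cX^+$ nor $\cY^-$, then by Lemma~\ref{lem:edges} it is a real point whose half-disc is a single sector $\w L$. In that case $x$ is unramified.

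So, after exchanging $x$ and $y$ if necessary, $P$ is one of the points analyzed above. The multiplicity of the branch is $\min(p,q)$. If it equals $2$, the characteristic is $(2;2j+1)$. It exceeds $2$ only in three situations:
\begin{itemize}
\item $\w{LXL}$ with $p=q=3$, where the characteristic is $(3;5)$;
\item $\w{XLY}$ with $p=q=3$, where it is $(3;j)$ with $j$ even;
\item $\w{LXLY}$ or $\w{XLYL}$ with $p=q=4$, where it is $(4;6,j)$ with $j$ odd.
\end{itemize}
This proves Corollary~\ref{cor:pq}. \qed

\section{The matrix models}\label{sec:models}

\subsection{Proof of Proposition~\ref{prop:limit}}\label{sec:tight}

After a rescaling $(M_1,M_2)\mapsto(\lambda M_1,\lambda^{-1}M_2)$, we may assume that $xV'(x)\ge2x^2-C$ and $yW'(y)\ge2y^2-C$. Write $a=M_1$, $b=M_2$. Integration by parts shows that \eqref{eq:loop} holds in expectation, with $\tr$ in place of $\tau$.

Put $m_k=\tr a^{2k}+\tr b^{2k}$. Take $Q=a^{2k-1}$ in the first equation and $Q=b^{2k-1}$ in the second. Since $|\tr ba^{2k-1}|+|\tr ab^{2k-1}|\le m_k$, we get in expectation
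\begin{equation}\label{eq:moments}
m_k\le Cm_{k-1}+\sum_{i+j=2k-2}\big(\tr a^i\tr a^j+\tr b^i\tr b^j\big).
\end{equation}
By H\"older's inequality the sum is at most $2k\,m_{k-1}$. So $\E m_k$ is bounded in $n$ for each $k$, which gives tightness.

A second integration by parts, as in the proof of Theorem~\ref{thm:unique}, shows that the difference of the two sides of each equation in \eqref{eq:loop} has second moment $O(n^{-2})$. So every limit is almost surely a tracial state satisfying \eqref{eq:loop}, and hence \eqref{eq:moments}. Bounding odd moments by the Cauchy--Schwarz inequality, we obtain $m_k\le C'\sum_{i+j=k-1}m_im_j$. This Catalan recursion gives $m_k\le(C'')^k$ for $k\ge1$. The state is therefore realized by bounded self-adjoint operators. \qed

\subsection{Proof of Theorem~\ref{thm:other}}

(a) As in Section~\ref{sec:tight}, every limit of $(M,B_n)$ is a bounded pair $(a,b)$ satisfying the first equation of \eqref{eq:loop}. So it is a coupled pair, and \eqref{eq:half} holds. Let $\beta_1,\dots,\beta_\ell$ be the atoms of $\nu$. By \eqref{eq:half},
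\[
(Y(x)-y)H(x,y)\prod_{j=1}^\ell(y-\beta_j)
\]
is a real polynomial whose leading coefficient in $y$ is $-1$. For large $x$, the root $y=Y(x)$ is simple. Let $\Sigma$ be the Riemann surface of the irreducible factor that contains it.

On each face of $\Gamma$ exactly one of $Y(x)-y$ and $H$ vanishes identically. Lemma~\ref{lem:edges} holds with the same proof, with $\cY^\pm$ empty and no edges of type (iii). Section~\ref{sec:local} then applies with no sector $\w Y$. The remaining patterns are the cyclic $\w{XL}$ and the real $\w X$, $\w{XL}$ and $\w{LXL}$. They give the stated exponents.

(b) Put
\[
a=\begin{pmatrix}0&X_1\\X_1^*&0\end{pmatrix},\qquad b=\begin{pmatrix}0&X_2^*\\X_2&0\end{pmatrix},\qquad \hat V(x)=\tfrac12V(x^2),\qquad\hat W(y)=\tfrac12W(y^2).
\]
Let $\Pi_1,\Pi_2$ be the projections onto the two blocks. The argument of Section~\ref{sec:tight} applies to the functionals $n^{-1}\Tr(\Pi_i\,\cdot\,)$. Their limits $\tau_1,\tau_2$ satisfy
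\[
\tau_1\big(Q(\hat V'(a)-b)\big)=(\tau_1\otimes\tau_2)(\partial_aQ),
\]
together with the equations obtained by exchanging the indices $1,2$, or exchanging $(a,\hat V)$ with $(b,\hat W)$. Moving the first letter of a monomial to the end exchanges $\tau_1$ and $\tau_2$, and the two functionals agree on polynomials in $a$. Any monomial containing $b$ can be rotated to the form $Qb$. Induction on the number of letters $b$ therefore gives $\tau_1=\tau_2$.

Hence $\tau_1$ is the law of a Hermitian solution for $\hat V,\hat W$. Its marginals are the symmetrized limiting singular value distributions of the two factors. By Theorem~\ref{thm:unique} they determine the moments $\tau_1((ab^2a)^j)$, which are those of the squared singular values of $X_1X_2$.

Suppose that $0\in\supp\mu$. By symmetry, $0$ is an interior point of the support with two equal exponents $\kappa$, where $\kappa=0$ if $\rho(0)>0$. The map $(x,y)\mapsto(-\bar x,-\bar y)$ preserves $\cX^+$, $\cL$ and $\cY^-$, fixes the point $P$ above $0$, and reverses orientation. This excludes the pattern $\w{LXLY}$, and with it the exponent $\frac25$. By Table~\ref{tab}, $\kappa$ is an even integer or one of $\frac13,\frac12,\frac32,\frac53$. Passing to squares gives $\gamma=(\kappa-1)/2$. \qed

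\subsection{Examples with $q=5$ and $q=6$}\label{sec:example}

Fix $e_1<e_2<e_3<e_4$ and $k\in\{1,2\}$, and put $D(x)=\prod_i(x-e_i)$. For a polynomial $g>0$ on $\R$ let
\[
h(x)=(x-e_2)^{2k}(x-c)g(x),\qquad\text{where $c\in(e_2,e_3)$ is fixed by }\int_{e_2}^{e_3}h\sqrt{|D|}\ud x=0.
\]
Normalize $g$ so that $|h|\sqrt{|D|}$ is the density of a probability measure $\mu_0$ on $[e_1,e_2]\cup[e_3,e_4]$. Let $V_0'$ be the polynomial part of $2\pi h\sqrt D$ at infinity. The Cauchy transform $G$ of $\mu_0$ then satisfies $V_0'-2G=2\pi h\sqrt D$. Since $h$ changes sign only at $c$, the Euler--Lagrange conditions hold, and $\mu_0$ is the equilibrium measure of $V_0$.

The number $G''(e_2)=2\int(e_2-x)^{-3}\ud\mu_0(x)$ depends continuously on $g$. It is positive if $g$ is concentrated near the midpoint of the first interval, and negative if $g$ is concentrated near the midpoint of the second. So we can choose $g$ with $G''(e_2)=0$.

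Now put $\sigma=-G'(e_2)$, $V(x)=V_0(x)+\sigma x^2/2$ and $W(y)=y^2/(2\sigma)$. Completing the square in \eqref{eq:model} shows that in the limit $a$ has law $\mu_0$ and $b=\sigma a+\sqrt\sigma\,s$. By subordination \cite{Bia}, the point $(x,y)=(x,\sigma x+G(x))$ lies on $\cY^+$ whenever $\im x>0$ and $\int|x-\xi|^{-2}\ud\mu_0(\xi)<\sigma$. This includes all points $x=e_2+i\eta$ with $\eta>0$.

In the local coordinate $z=\sqrt{x-e_2}$, the first odd term of $y$ is $z^{4k+1}$. The terms $z^2$ and $z^4$ vanish by our choices, and $G'''(e_2)\ne0$ when $k=2$. So $y-y_0$ has order $5$ for $k=1$ and order $6$ for $k=2$. Theorem~\ref{thm:class}, with the two matrices exchanged, shows that the limiting density of $M_2$ has the exponents $\{\frac25,\frac25\}$ in the first case and $\{\frac13,\frac13\}$ in the second.

\end{document}
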